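\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.8cm]{geometry}

\newtheorem{observation}{Observation}
\newtheorem{question}{Question}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cJ}{\mathcal J}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Sharp asymptotics for the maximal perimeter]{Sharp asymptotics for the maximal perimeter of convex sets with respect to probability measures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 52A40, 60G15}

\begin{abstract}
Livshyts proved that, under a mild hypothesis on a random vector $X$ in $\R^n$, some convex set has perimeter at least $C\frac{\sqrt n}{\sqrt[4]{\Var|X|}\sqrt{\E|X|}}$ with respect to the law of $X$. We remove the hypothesis and refine the estimate to one in terms of the distribution of $|X|$. We then show that the refined estimate is asymptotically an equality for rotation invariant vectors whose norm obeys a local central limit theorem.

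In particular, we find the asymptotic constant in Ball's reverse isoperimetric problem for the Gaussian measure. The maximal Gaussian perimeter of a convex set in $\R^n$ is $(\kappa+o(1))(2n)^{1/4}$, where $\kappa$ is given by an explicit maximization over two real parameters. Thus Nazarov's random polytopes are asymptotically optimal.
\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a random vector in $\R^n$, $n\geq2$, with an absolutely continuous law $\mu$. The $\mu$-perimeter of a convex set $Q$, and the maximal perimeter of $\mu$, are
$$\mu^+(\partial Q)=\liminf_{\epsilon\to+0}\frac{\mu((Q+\epsilon B_2^n)\setminus Q)}{\epsilon},\qquad \Gamma(X)=\Gamma(\mu)=\sup_{Q\ \mathrm{convex}}\mu^+(\partial Q).$$

For the standard Gaussian measure $\gamma=\gamma_n$, Ball \cite{ball} proved that $\Gamma(\gamma_n)\leq4n^{1/4}$. This bound governs the dependence on the dimension in the Berry--Esseen theorem of Bentkus \cite{bent}. Nazarov \cite{naz} showed that the order is correct, and that all limit points of $n^{-1/4}\Gamma(\gamma_n)$ lie between $e^{-5/4}\approx0.286$ and $0.64$. Rai\v c \cite{raic} lowered the upper constant to $0.59$. Nadimpalli and Pascale \cite{NP} gave another analysis of Nazarov's random polytopes, and Ivanisvili and Xie \cite{IX}, by a better choice of the parameters of these polytopes, raised the lower constant to $0.31258$. To our knowledge these were the best bounds, and the limit was not known to exist.

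Livshyts found the order of $\Gamma(\mu)$ for the densities $C_{n,p}e^{-|x|^p/p}$ in \cite{L1}, and for all rotation invariant log-concave measures in \cite{L2}. In \cite{L} she proved that the lower bound requires neither symmetry nor log-concavity: if $\sqrt{\Var|X|}\leq\alpha\E|X|$ with $\alpha<1$, then
\begin{equation}\label{liv}
\Gamma(X)\geq C\frac{\sqrt n}{\sqrt[4]{\Var|X|}\sqrt{\E|X|}},
\end{equation}
where $C=C(\alpha)$ tends to $0.06$ as $\alpha\to0$ and to $0$ as $\alpha\to1$. For isotropic log-concave vectors, (\ref{liv}) and the thin shell theorem of Klartag and Lehec \cite{KL} give $\Gamma(X)\geq cn^{1/4}$. The upper bound $Cn^2$ from \cite{L} was improved to $Cn^{3/2}$ by Brazitikos, Giannopoulos, Hmadi and Tziotziou \cite{BGHT}, and to the optimal $Cn$ by Eskenazis, Giannopoulos and Tziotziou \cite{EGT}.

Our subject is the sharp form of (\ref{liv}). Let $\varphi$ and $\Phi$ be the standard normal density and distribution function, and let
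$$G(t)=e^{t-e^t}$$
be the Gumbel density. For a probability density $\psi$ on $\R$ put
$$\kappa(\psi)=\sup_{a>0,\ b\in\R}\sqrt a\int_\R G(as+b)\psi(s)\,ds,\qquad \kappa=\kappa(\varphi).$$
Let $c_n=(1+o(1))\sqrt n$ be the expected norm of a standard Gaussian vector in $\R^{n-1}$. We start with the lower bound.

\begin{theorem}\label{lb}
Let $X$ be an absolutely continuous random vector in $\R^n$. For all $a,R,W>0$ and $b\in\R$,
\begin{equation}\label{lb-eq}
\Gamma(X)\geq\frac{c_n}{\sqrt{RW}}\left(\sqrt a\,\E\,G\Big(a\frac{|X|-R}{W}+b\Big)-\epsilon_{a,b}\Big(\frac WR\Big)\right),
\end{equation}
where the function $\epsilon_{a,b}$ depends neither on $X$ nor on $n$, and $\epsilon_{a,b}(w)\to0$ as $w\to0$.

Moreover, (\ref{liv}) holds with an absolute constant $C>0$ whenever $\E|X|^2<\infty$. It holds with $C=0.22$ if $1/n$ and $\sqrt{\Var|X|}/\E|X|$ are less than a suitable absolute constant.
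\end{theorem}

The main result of the paper is the matching upper bound.

\begin{theorem}\label{ub}
Let $X_n$ be rotation invariant random vectors in $\R^n$, and let $R_n,w_n>0$ satisfy $w_n\to0$ and $nw_n\to\infty$. Suppose that $w_n^{-1}\log(|X_n|/R_n)$ has a density $\psi_n$, that $\sup_{n,s}e^{|s|}\psi_n(s)<\infty$, and that $\psi_n$ converges locally uniformly to a continuous density $\psi$. Then
\begin{equation}\label{ub-eq}
\kappa(\psi)-o(1)\leq R_n\sqrt{\frac{w_n}{n}}\;\Gamma(X_n)\leq\frac12\|\psi\|_2+o(1).
\end{equation}
If $\psi=\varphi$, then the lower bound is the exact asymptotics:
\begin{equation}\label{exact}
\Gamma(X_n)=\frac{\kappa+o(1)}{R_n}\sqrt{\frac n{w_n}}=(\kappa+o(1))\frac{\sqrt n}{\sqrt[4]{\Var|X_n|}\sqrt{\E|X_n|}}.
\end{equation}
\end{theorem}

\begin{corollary}\label{cor}
For the standard Gaussian measure,
$$\lim_{n\to\infty}\frac{\Gamma(\gamma_n)}{n^{1/4}}=2^{1/4}\kappa.$$
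For each fixed $p>0$, the maximal perimeter of the density $C_{n,p}e^{-|x|^p/p}$ is $(\kappa+o(1))p^{\frac14}n^{\frac34-\frac1p}$. Also, $\Gamma(X_n)$ is given by the last expression in (\ref{exact}) for all rotation invariant log-concave $X_n$ such that $(|X_n|-\E|X_n|)/\sqrt{\Var|X_n|}$ converges in law to $N(0,1)$.
\end{corollary}

The bound computed in \cite{IX} is, after a change of variables, the expression defining $2^{1/4}\kappa$ at $a\approx1.063$, $b\approx-0.26$. The Cauchy--Schwarz inequality gives $\kappa\leq\frac12\|\varphi\|_2$. Hence
$$0.31258\leq2^{1/4}\kappa\leq\tfrac12(2\pi)^{-1/4}<0.3159.$$
In the Gaussian case, therefore, the lower bound is that of \cite{naz} and \cite{IX}. What is new is that no convex set does better.

\begin{observation}
By Theorem \ref{lb}, inequality (\ref{liv}) holds with $C=\kappa-o(1)$, where $\kappa>0.2628$, for every sequence of absolutely continuous vectors whose standardized norms converge in law to $N(0,1)$. By Corollary \ref{cor}, this constant is the best possible.
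\end{observation}

\begin{observation}
Without normality, the best constant in (\ref{liv}), in the limit $n\to\infty$ and $\alpha\to0$, lies between $0.22$ and $0.26$. For the upper bound, apply (\ref{ub-eq}) to $\psi(s)=\frac{3}{4\sqrt5}(1-s^2/5)_+$, which has variance $1$ and $\|\psi\|_2^2=\frac{3}{5\sqrt5}$. We do not determine this constant exactly.
\end{observation}

Theorem \ref{ub} rests on a dimension-free inequality. For a convex body $Q$ with outer unit normal $\nu$, write
$$S(Q)=\gamma^+(\partial Q)=\int_{\partial Q}\varphi_n,\qquad I(Q)=\int_{\partial Q}\ip{x}{\nu}\varphi_n=\frac{d}{dt}\Big|_{t=1}\gamma(tQ),$$
where $\varphi_n$ is the density of $\gamma_n$. The quantity $I(Q)$ is the total convex influence of De, Nadimpalli and Servedio \cite{DNS}. It was asked in \cite{NP} whether it can yield good upper bounds for the perimeter.

\begin{theorem}\label{ent}
There is a function $\eta\geq0$, with $\eta(\lambda)\to0$ as $\lambda\to\infty$, such that for every convex body $Q$, in every dimension, and every $\lambda\geq1$,
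$$2\lambda S(Q)-I(Q)\leq\lambda^2\Big(\gamma(Q)\log\frac1{\gamma(Q)}+\eta(\lambda)\Big).$$
\end{theorem}

The choice $\lambda=I(Q)/S(Q)$, when this ratio is large, gives
$$S(Q)^2\leq I(Q)\Big(\gamma(Q)\log\frac1{\gamma(Q)}+o(1)\Big).$$
Centered cubes of a fixed measure attain equality in the limit. Our proof uses compactness, so it gives no rate for $\eta$ or for the errors in Theorem \ref{ub}.

Section 2 contains the proof of Theorem \ref{lb}, and Section 3 that of Theorem \ref{ent}. Theorem \ref{ub} and Corollary \ref{cor} are obtained in Section 4, using two one-dimensional lemmas from the appendix. Throughout, $Z$ and $Z'$ are independent standard Gaussian vectors, $\zeta$ is a standard normal variable, $\bar\Phi=1-\Phi$ and $t_\pm=\max(\pm t,0)$.

\section{Proof of Theorem \ref{lb}.}

The construction is Nazarov's \cite{naz}, with Gaussian normals as in \cite{L}. As in \cite{IX}, the gain comes from integrating over the whole distribution of the norm. The next lemma lets us avoid regularity assumptions on the density.

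\begin{lemma}\label{layer}
Let $\nu_1,\dots,\nu_N$ be distinct unit vectors, $h_i\in\R$, and $Q_t=\bigcap_i\{x:\ip{x}{\nu_i}\leq h_i+t\}$. Then $\mu(Q_t)-\mu(Q_0)\leq t\,\Gamma(\mu)$ for $t>0$.
\end{lemma}
\begin{proof}
Let $U_i$ be the open set on which $\ip{x}{\nu_j}-h_j$ is maximized only by $j=i$. These sets cover $\R^n$ up to a null set. Partition each $U_i$ into countably many boxes $B$ with one axis parallel to $\nu_i$. The functions $m_B(t)=\mu(B\cap Q_t)$ are absolutely continuous. For $t$ outside a countable set, and for each $B$, we have
$$B\cap(Q_{t+\epsilon}\setminus Q_t)\subset(Q_t+\epsilon B_2^n)\setminus Q_t$$
once $\epsilon$ is small. Hence $\sum_Bm_B'(t)\leq\mu^+(\partial Q_t)\leq\Gamma(\mu)$ for almost every $t$. Now integrate in $t$.
\end{proof}

\subsection{Proof of Theorem \ref{lb}.}
Fix $\rho\geq0$ and $m>0$. Let $Y_1,Y_2,\dots$ be independent standard Gaussian vectors, let $N$ be an independent Poisson variable with mean $m$, and put
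$$Q_t=\{x:\ \ip{x}{Y_i}\leq\rho+t|Y_i|\ \text{ for all }i\leq N\}.$$
For $x\neq0$, the projection $Y'$ of $Y_1$ onto $x^\perp$ is independent of $\ip{x}{Y_1}$, and $|Y'|\leq|Y_1|$. So for $t\geq0$,
$$P(x\in Q_t)\geq\exp\Big(-m\,\E\,\bar\Phi\Big(\frac{\rho+t|Y'|}{|x|}\Big)\Big),$$
with equality at $t=0$. Take expectations in Lemma \ref{layer}, divide by $t$ and let $t\to0$. Fatou's lemma gives
\begin{equation}\label{basic}
\Gamma(X)\geq c_n\,\E\left[\frac m{|X|}\,\varphi\Big(\frac\rho{|X|}\Big)\exp\Big(-m\bar\Phi\Big(\frac\rho{|X|}\Big)\Big)\right].
\end{equation}

By scaling, assume that $R=1$ and $W=w$. Choose $\rho=\sqrt{a/w}$ and $m=e^b/\bar\Phi(\rho)$, and write $|X|=1+ws$. As $w\to0$, locally uniformly in $s$,
$$\frac{\rho^2}{2|X|^2}=\frac{\rho^2}2-as+o(1).$$
Since $\bar\Phi(t)\sim\varphi(t)/t$ as $t\to\infty$, the bracket in (\ref{basic}), divided by $\rho$, converges to $G(as+b)$ locally uniformly. The bracket is nonnegative and $G$ vanishes at $\pm\infty$. So the bracket is at least $\rho\,(G(as+b)-o(1))$, uniformly over all $s$. This proves (\ref{lb-eq}).

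Now let $R=\E|X|$ and $W=\sqrt{\Var|X|}$. With $y=e^t$ we have $G''(t)=(1-3y+y^2)ye^{-y}\geq-\frac5{4e}$, and so $G(t)\geq\frac1e(1-\frac58t^2)$. For $b=0$ and $a^2=8/25$, the main term in the parentheses of (\ref{lb-eq}) is thus at least $\frac4{5e}(8/25)^{1/4}>0.221$. This proves the remaining assertions when $W/R$ is below an absolute constant $w_0$. If $W/R\geq w_0$, use (\ref{basic}) with $\rho=0$ and $m=2$:
$$\Gamma(X)\geq\frac{2\varphi(0)}ec_n\,\E\frac1{|X|}\geq\frac{2\varphi(0)}e\,\frac{c_n}R\geq\frac{2\varphi(0)\sqrt{w_0}}e\,\frac{c_n}{\sqrt{RW}}.\qquad\square$$

\section{Proof of Theorem \ref{ent}.}

We shall write $\gamma(Q)\log\frac1{\gamma(Q)}$ as an integral of Fisher information along the heat flow, and compare the contribution of each facet of $Q$ with that of a half-space. The obstacle is cancellation between facets which are close to the same point and whose normals make an obtuse angle. We first show that such pairs of facets are rare.

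\subsection{Positivity for nearly active normals.}
Consider finitely many unit vectors $\nu_i\in\R^n$ and numbers $h_i\in\R$. Put
$$\xi_i(x)=\ip{x}{\nu_i}-h_i,\qquad f(x)=\max_i\xi_i(x).$$
The following lemma is proved by Slepian's interpolation. It was suggested by Hu's correlation inequality for convex functions \cite{hu}.

\begin{lemma}\label{comp}
For $c>0$ let
$$\Delta(x,y)=\max_{i,j}\Big[c\big(\xi_i(x)-f(x)\big)+c\big(\xi_j(y)-f(y)\big)-\ip{\nu_i}{\nu_j}\Big].$$
Then $\E\,\Delta(Z,\rho Z+\sqrt{1-\rho^2}Z')$ is non-increasing in $\rho\in[0,1]$.
\end{lemma}
\begin{proof}
The terms containing $f$ contribute a constant, so we may replace $\Delta$ by $F=\max_{i,j}F_{ij}$, where $F_{ij}(x,y)=c\xi_i(x)+c\xi_j(y)-\ip{\nu_i}{\nu_j}$. The distributional Hessian of $F$ is carried by the hypersurfaces separating its domains of linearity. On the one between $\{F=F_{ij}\}$ and $\{F=F_{kl}\}$ it has density $\theta\otimes\theta/|\theta|$, where $\theta=c(\nu_i-\nu_k,\nu_j-\nu_l)$. At a point of this hypersurface,
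$$0\leq F_{ij}+F_{kl}-F_{il}-F_{kj}=-\ip{\nu_i-\nu_k}{\nu_j-\nu_l}.$$
Hence $\sum_{m=1}^n\partial_{x_m}\partial_{y_m}F$ is a nonpositive measure. For $\rho<1$, the joint density $p_\rho$ of our two Gaussian vectors satisfies $\partial_\rho p_\rho=\sum_m\partial_{x_m}\partial_{y_m}p_\rho$. Integrating by parts, we get $\frac d{d\rho}\int Fp_\rho\leq0$. The endpoint $\rho=1$ follows by continuity.
\end{proof}

The next statement resembles Talagrand's positivity principle for spin glasses (see \cite{pan}). That principle involves a random perturbation of the system, which is not available to us. Below, the index of the sequence is suppressed, and the dimension and the number of vectors vary arbitrarily.

\begin{proposition}\label{pos}
Consider a sequence of families $(\nu_i,h_i)$ and of numbers $\lambda\to\infty$ such that $\E\max_i\ip{Z}{\nu_i}\leq\lambda$. Let
$$\cN_K(x)=\{\nu_i:\ \xi_i(x)\geq f(x)-K/\lambda\}.$$
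Then, for all fixed $K,\epsilon>0$:
\begin{enumerate}
\item[(a)] the least size of an $\epsilon$-net in $\cN_K(Z)$ is bounded in probability;
\item[(b)] $r_K:=\max\{\ip{\nu}{\nu'}_-:\ \nu,\nu'\in\cN_K(Z)\}$ tends to $0$ in probability.
\end{enumerate}
\end{proposition}
\begin{proof}
(a) By the definition of $\cN_K$,
$$\max_{\nu\in\cN_K(Z)}\ip{Z'}{\nu}\leq K+\lambda\big(f(Z+Z'/\lambda)-f(Z)\big).$$
The vector $Z+Z'/\lambda$ has the law of $\sqrt{1+\lambda^{-2}}\,Z$, and $f(tx)\leq f(x)+(t-1)\max_i\ip{x}{\nu_i}$ for $t\geq1$. So the right side has expectation at most $K+\frac12$. Sudakov's inequality \cite{LT} states that a set $T\subset\R^n$ has an $\epsilon$-net of size $N$ with $\epsilon\sqrt{\log N}\leq C\,\E\sup_{\nu\in T}\ip{Z'}{\nu}$. Applying it conditionally on $Z$, we get (a).

\medskip
(b) Let $i(x)$ be the least index with $\xi_i(x)=f(x)$, and let $\nu(x)=\nu_{i(x)}$. For $t>0$ put
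$$Z_t=e^{-t/\lambda^2}Z+\tau Z',\qquad\tau=\sqrt{1-e^{-2t/\lambda^2}},\qquad q(t)=\E\ip{\nu(Z)}{\nu(Z_t)}.$$
The pair $(Z,Z_t)$ is exchangeable. By the Hermite expansion, $q$ is non-increasing with values in $[0,1]$. Passing to a subsequence, we may assume that $q(t)\to q_\infty(t)$ for every positive integer $t$. From now on $t$ is an integer, and $q_*=\lim_{t\to\infty}q_\infty(t)$. Fix $M>0$, and let $\Delta$ be as in Lemma \ref{comp} with $c=\lambda/M$. We estimate $\E\Delta(Z,Z)$ from both sides.

\medskip
\emph{The upper estimate.} For a unit vector $\theta$, a number $a>0$ and $\nu',\nu''\in\cN_{2M}(y)$,
$$a\ip{\theta}{\nu'-\nu''}\leq f(y+a\theta)+f(y-a\theta)-2f(y)+4M/\lambda.$$
Since $f$ is $1$-Lipschitz, the function $a\mapsto\E[f(Z_t+a\theta)\mid Z]$ has second derivative at most $1/\tau$. Taking $a=\sqrt{4M\tau/\lambda}$, we get
$$\E\Big[\max_{\nu'\in\cN_{2M}(Z_t)}|\ip{\theta}{\nu'-\nu(Z_t)}|\ \Big|\ Z\Big]\leq4\sqrt{\frac M{\lambda\tau}}$$
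for every unit vector $\theta$ determined by $Z$. Let $\theta$ run over a smallest $\epsilon$-net in $\cN_{2M}(Z)$, of size $N_\epsilon$. Then the variable
$$D_t=\max\big\{|\ip{\nu}{\nu'-\nu(Z_t)}|:\ \nu\in\cN_{2M}(Z),\ \nu'\in\cN_{2M}(Z_t)\big\}$$
satisfies $\E[D_t\mid Z]\leq\min\big(2,\,2\epsilon+4N_\epsilon\sqrt{M/(\lambda\tau)}\big)$. As $\lambda\tau\to\sqrt{2t}$, part (a) gives
$$\lim_{t\to\infty}\limsup_{\lambda\to\infty}\E D_t=0.$$

We have $\Delta\geq-1$, so a pair $(i,j)$ which attains $\Delta(x,y)$ has $\nu_i\in\cN_{2M}(x)$ and $\nu_j\in\cN_{2M}(y)$. For such a pair at $(Z,Z_t)$,
$$\Delta(Z,Z_t)\leq-\ip{\nu_i}{\nu_j}\leq-\ip{\nu(Z)}{\nu(Z_t)}+D_t+D_t',$$
where $D_t'$ is $D_t$ with $Z$ and $Z_t$ exchanged. By Lemma \ref{comp}, $\E\Delta(Z,Z)\leq-q(t)+2\E D_t$. Letting $\lambda\to\infty$ and then $t\to\infty$, we obtain, for every $M$,
\begin{equation}\label{above}
\limsup_{\lambda\to\infty}\E\Delta(Z,Z)\leq-q_*.
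\end{equation}

\emph{The lower estimate.} Let
$$m_t=\E[\nu(Z_t)\mid Z],\qquad e_t=\lambda\,\E[f(Z)-\xi_{i(Z_t)}(Z)\mid Z]\geq0.$$
Then $\E|m_t|^2=q(2t)$. Since $\xi_{i(Z_t)}(Z)=f(Z_t)-\ip{\nu(Z_t)}{Z_t-Z}$, we also have
$$\E e_t=\lambda\,\E\ip{\nu(Z_t)}{Z_t-Z}=\lambda(1-e^{-t/\lambda^2})\,\E\ip{\nu(Z)}{Z}\leq t.$$
In the definition of $\Delta(Z,Z)$, replace the maximum by the average over independent $i$ and $j$, each having the conditional law of $i(Z_t)$ given $Z$. This gives $\Delta(Z,Z)\geq-|m_t|^2-2e_t/M$. If $r_K>0$, the pair which attains $r_K$ gives $\Delta(Z,Z)\geq r_K-2K/M$. Whether or not $r_K$ vanishes, it follows that
$$r_K\leq\Delta(Z,Z)+|m_t|^2+2(e_t+K)/M.$$
Together with (\ref{above}), this yields
$$\limsup_{\lambda\to\infty}\E r_K\leq q_\infty(2t)-q_*+2(t+K)/M.$$
Let $M\to\infty$, and then $t\to\infty$.
\end{proof}

\subsection{Two estimates for polytopes.}
All polytopes below are bounded and have nonempty interior. The first estimate uses disjoint prisms over the facets, as Nazarov does in \cite{naz}.

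\begin{lemma}\label{poly}
Let $Q=\bigcap_i\{x:\ip{x}{\nu_i}\leq h_i\}$ be a polytope with distinct unit normals $\nu_i$ and facets $F_i$, and let $S_i=\int_{F_i}\varphi_n$. Then, for $0<u\leq1$, $\lambda\geq1$ and every $k$,
\begin{align}
u\sum_iS_ie^{-uh_i/2}&\leq2\gamma(Q+B_2^n),\label{prism}\\
\sum_iS_i(3\lambda-h_i)_+&\leq7\lambda^2\gamma(Q+B_2^n),\label{crude}\\
\frac{\varphi(h_k)}{\Phi(h_k)}\,\gamma(Q)&\leq\sum_iS_i\ip{\nu_k}{\nu_i}_+.\label{half}
\end{align}
\end{lemma}
\begin{proof}
The prisms $F_i+[0,u]\nu_i$ lie in $Q+B_2^n$ and have disjoint interiors. The measure of the $i$-th one is $S_i\int_0^ue^{-h_it-t^2/2}dt$, which is at least $e^{-1/2}uS_ie^{-uh_i/2}$ by Jensen's inequality. This gives (\ref{prism}). To get (\ref{crude}), take $u=1/\lambda$ and use $(3-x)_+\leq2\sqrt e\,e^{-x/2}$.

The vector field $\frac\Phi\varphi(\ip{x}{\nu_k})\varphi_n(x)\nu_k$ has divergence $\varphi_n$. Therefore
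$$\gamma(Q)=\sum_i\ip{\nu_k}{\nu_i}\int_{F_i}\frac\Phi\varphi(\ip{x}{\nu_k})\,\varphi_n(x).$$
Since $\Phi/\varphi$ is increasing and $\ip{x}{\nu_k}\leq h_k$ on $Q$, this implies (\ref{half}).
\end{proof}

\subsection{Proof of Theorem \ref{ent}.}
The quantities $\gamma(Q)$, $S(Q)$ and $I(Q)=\int_Q(n-|x|^2)d\gamma$ are continuous on convex bodies, so it suffices to treat polytopes. For them, (\ref{crude}) gives
\begin{equation}\label{seven}
2\lambda S(Q)-I(Q)=\sum_iS_i(2\lambda-h_i)\leq7\lambda^2.
\end{equation}
Hence, if the theorem is false, there are $\epsilon_0>0$, a sequence $\lambda\to\infty$ and polytopes $Q$ of measure $p$ such that
\begin{equation}\label{contra}
\sum_iS_i(2\lambda-h_i)\geq\lambda^2\Big(p\log\frac1p+\epsilon_0\Big).
\end{equation}

\emph{Step 1: a priori bounds.} From (\ref{contra}) and (\ref{crude}) we get
\begin{equation}\label{apriori}
\gamma(Q+B_2^n)\geq\frac{\epsilon_0}7,\qquad\sum_iS_i\leq7\lambda,\qquad\sum_iS_i(h_i-2\lambda)_+\leq7\lambda^2.
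\end{equation}
Fix $L>2$. The function $f_L=\max\{\xi_i:h_i\leq L\lambda\}$ is $1$-Lipschitz, so $\Var f_L(Z)\leq1$. It is at most $1$ on $Q+B_2^n$, and hence $\E f_L(Z)\leq1+\sqrt{7/\epsilon_0}$. Thus, eventually,
\begin{equation}\label{width}
\E\max\{\ip{Z}{\nu_i}:\ h_i\leq L\lambda\}\leq(L+1)\lambda.
\end{equation}

\emph{Step 2: the heat flow.} For $\sigma\in(0,1)$ let $Y=\sqrt{1-\sigma^2}Z$, and consider the random polytope
$$Q'=\frac{Q-Y}\sigma=\bigcap_i\{x:\ip{x}{\nu_i}\leq z_i\},\qquad z_i=-\frac{\xi_i(Y)}\sigma.$$
Let $g=\gamma(Q')$, let $a_i$ be the Gaussian areas of the facets of $Q'$, and let
$$v=\sum_ia_i\nu_i=-\int_{Q'}x\,d\gamma.$$
The Cauchy--Schwarz inequality gives $|v|^2\leq g$. The gradient of $g$ as a function of $Y$ is $-v/\sigma$. Let $B_t$ be a Brownian motion, and apply It\^o's formula to $M_t\log M_t$, where $M_t=P(B_1\in Q\mid B_t)$. With $t=1-\sigma^2$ we get the standard entropy identity
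\begin{equation}\label{debruijn}
p\log\frac1p=\int_0^1\E\frac{|v|^2}g\,\frac{d\sigma}\sigma.
\end{equation}
Next, $a_i=\sigma\int_{F_i}\sigma^{-n}\varphi_n((x-Y)/\sigma)$. Given $Y+\sigma Z'=x$, the vector $Y$ is normal with mean $(1-\sigma^2)x$ and covariance $\sigma^2(1-\sigma^2)\mathrm{Id}$. So for every Borel function $\chi\geq0$,
\begin{equation}\label{palm}
\E\,a_i\chi(z_i)=\sigma S_i\,\E\,\chi\big(\sigma h_i+\sqrt{1-\sigma^2}\,\zeta\big).
\end{equation}

\emph{Step 3: there is no cancellation.} Fix $u>0$ and take $\sigma=u/\lambda$. We claim that
\begin{equation}\label{D}
D:=\sum_{i,j}a_ia_j\ip{\nu_i}{\nu_j}_-\to0\quad\text{in probability}.
\end{equation}
Fix $L>2$ and $K\geq uL$. Let $\cJ=\{i:h_i\leq L\lambda,\ z_i\leq K\}$ and $A_\cJ=\sum_{i\in\cJ}a_i$. By (\ref{prism}), applied to $Q'$ with prisms of height $1$,
\begin{equation}\label{AJ}
A_\cJ\leq2e^{K/2}\,\Phi\big(1+\min_iz_i\big).
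\end{equation}
In particular $A_\cJ$ is bounded. On the event $\{A_\cJ\geq\epsilon\}$ we have $\min_iz_i\geq-K'$, where $K'=K'(K,\epsilon)$. On this event, every $i\in\cJ$ therefore satisfies
$$\xi_i(Y)\geq f_L(Y)-u(K+K')/\lambda.$$
By (\ref{width}), Proposition \ref{pos} applies to the family $\{(\nu_i,h_i/\sqrt{1-\sigma^2}):h_i\leq L\lambda\}$, with $(L+1)\lambda$ in place of $\lambda$. We have shown that for this family and some constant $K''$,
\begin{equation}\label{incl}
\{\nu_i:i\in\cJ\}\subset\cN_{K''}(Z)\quad\text{on the event }\{A_\cJ\geq\epsilon\}.
\end{equation}
As $\epsilon$ is arbitrary, Proposition \ref{pos}(b) shows that the part of $D$ with $i,j\in\cJ$ tends to $0$ in probability. The rest of $D$ is at most $2(\sum_ia_i)(\sum_{i\notin\cJ}a_i)$. By (\ref{palm}) and (\ref{apriori}),
$$\E\sum_ia_i\leq7u,\qquad\E\sum_{i\notin\cJ}a_i\leq7u\Big(\frac1{L-2}+\bar\Phi(K-uL)\Big).$$
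The last bound is as small as we wish if $L$, and then $K$, are large. This proves (\ref{D}).

\medskip
\emph{Step 4: comparison with half-spaces.} Keep $\sigma=u/\lambda$. Fix $L>2$ and a continuous compactly supported function $\chi$ with $0\leq\chi\leq\varphi/\Phi$. Put $T=\sum_{h_i\leq L\lambda}a_i\chi(z_i)$. We claim that
\begin{equation}\label{T}
\E\Big(T-\frac{|v|^2}g\Big)_+\to0.
\end{equation}
Choose $K$ so large that $\chi$ vanishes on $[K,\infty)$. Then $T\leq\|\chi\|_\infty A_\cJ$, and $T$ is bounded. By (\ref{half}), applied to $Q'$,
$$|v|^2+D=\sum_{i,j}a_ia_j\ip{\nu_i}{\nu_j}_+\geq gT,$$
so that $T-|v|^2/g\leq D/g$. It remains to bound $g$ from below.

Let $N$ be the least number of sets of diameter at most $1$ into which $\{\nu_i:i\in\cJ\}$ can be partitioned. Within each of these sets the scalar products are at least $\frac12$. Hence
$$g+D\geq|v|^2+D=\sum_{i,j}a_ia_j\ip{\nu_i}{\nu_j}_+\geq\frac{A_\cJ^2}{2N}.$$
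For every $\epsilon>0$, the variable $N1_{\{T\geq\epsilon\}}$ is bounded in probability, by (\ref{incl}) and Proposition \ref{pos}(a). With (\ref{D}), this shows that $(D/g)1_{\{T\geq\epsilon\}}\to0$ in probability. Since $T$ is bounded, (\ref{T}) follows.

\medskip
\emph{Step 5: integration.} Fix $0<u_0<u_1$ and restrict the integral in (\ref{debruijn}) to $\sigma=u/\lambda$ with $u\in[u_0,u_1]$. By (\ref{AJ}), $T$ is bounded uniformly in such $u$. So (\ref{T}), dominated convergence and (\ref{palm}) give
$$p\log\frac1p\geq\frac1\lambda\sum_{h_i\leq L\lambda}S_i\,H\Big(\frac{h_i}\lambda\Big)-o(1),\qquad H(x)=\int_{u_0}^{u_1}\E\chi(ux+\zeta)\,du.$$
Here we replaced $\sqrt{1-\sigma^2}\zeta$ by $\zeta$, using the uniform continuity of $\chi$ and $\sum_iS_i\leq7\lambda$.

As $\chi\uparrow\varphi/\Phi$, $u_0\downarrow0$ and $u_1\uparrow\infty$, the continuous functions $H$ increase to $+\infty$ for $x\leq0$. For $x>0$ they increase to
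$$\frac1x\,\E\int_\zeta^\infty\frac{\varphi}{\Phi}=\frac1x\,\E\log\frac1{\Phi(\zeta)}=\frac1x\geq2-x.$$
By compactness, given $\epsilon>0$ we can choose $\chi,u_0,u_1$ so that $H(x)\geq2-x-\epsilon$ on $[-L,L]$. The facets with $h_i>L\lambda$ make a nonpositive contribution to the left side of (\ref{contra}). By (\ref{prism}) with $u=1/\lambda$, those with $h_i<-L\lambda$ contribute at most $2(L+2)e^{-L/2}\lambda^2$. Consequently,
$$\frac1{\lambda^2}\sum_iS_i(2\lambda-h_i)\leq p\log\frac1p+7\epsilon+2(L+2)e^{-L/2}+o(1).$$
For large $L$ and small $\epsilon$ this contradicts (\ref{contra}). $\square$

\section{Sharp upper bounds for the maximal perimeter}

We first bound the Gaussian perimeter on average over a short range of dilations, in any dimension. Then we compare a rotation invariant measure with a mixture of Gaussian measures.

\subsection{Dilations of a convex body.}
Write $\Lambda(Q)=\log\frac1{\gamma(Q)}$. Together with log-concavity, Theorem \ref{ent} limits the rate at which $\Lambda$ can decay under dilation.

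\begin{lemma}\label{dil}
Let $Q$ be a polytope with $\lambda:=I(Q)/S(Q)\geq1$. Then for $0\leq\epsilon<1$,
$$\Lambda((1+\epsilon)Q)\geq(1-\epsilon)^{\lambda^2}\Lambda(Q)-\frac{\eta(\lambda)}{\gamma(Q)}.$$
\end{lemma}
\begin{proof}
Keep the normals $\nu_i$ fixed, and regard the measure of $\bigcap_i\{\ip{x}{\nu_i}\leq h_i\}$ as a function of the heights $h_i$. It is continuous, and it is log-concave by Pr\'ekopa's theorem. Where it is positive it is $C^1$, and its partial derivatives are the Gaussian areas of the facets. Let $y(t)$ be its value at the heights
$$h_i(t)=2\lambda+e^{-t/\lambda^2}\Big(h_i+\frac{2\epsilon}{1-\epsilon}(h_i-\lambda)-2\lambda\Big).$$
By the choice of $\lambda$ we have $\sum_iS_i(h_i(0)-h_i)=0$. Log-concavity therefore gives $y(0)\leq\gamma(Q)$. At the time $t_*$ defined by $e^{-t_*/\lambda^2}=1-\epsilon$, we have $h_i(t_*)=(1+\epsilon)h_i$. Since $h_i'(t)=(2\lambda-h_i(t))/\lambda^2$, Theorem \ref{ent} says that
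$$y'\leq y\log(1/y)+\eta(\lambda)\quad\text{whenever }y>0.$$

If $y(t_*)\leq\gamma(Q)$, there is nothing to prove. Otherwise let $t_1$ be the last time in $[0,t_*]$ at which $y=\gamma(Q)$. On $[t_1,t_*]$ the function $z=\log(1/y)$ satisfies $z'\geq-z-\eta(\lambda)/\gamma(Q)$. Hence $z(t_*)\geq e^{-t_*}\Lambda(Q)-\eta(\lambda)/\gamma(Q)$.
\end{proof}

\begin{proposition}\label{avg}
Let $A>0$, and let $\psi\geq0$ be continuous on $[-A,A]$. Then
$$\limsup_{\beta\to+0}\ \sup_Q\ \sqrt\beta\int_{-A}^A\psi(s)\,S(e^{-\beta s}Q)\,ds\leq\frac12\|\psi\|_{L^2[-A,A]},$$
where $Q$ runs over all convex bodies in all dimensions. If $\psi=\varphi$, the right side may be replaced by $\kappa$.
\end{proposition}
\begin{proof}
By approximation it suffices to consider a sequence $\beta\to0$ and a sequence of polytopes $Q$. By (\ref{prism}), in every dilate of $Q$ the facets with $h_i\leq0$ have total Gaussian area at most $2$. If we drop these constraints and intersect with a large centered cube, the other facets only grow. So we may assume that the origin is interior to $Q$. Put
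$$p(s)=\gamma(e^{-\beta s}Q),\qquad J(s)=\sqrt\beta\,S(e^{-\beta s}Q),\qquad r(s)=\frac{J(s)^2}{p'(s)^2}.$$
Then $-p'(s)=\beta I(e^{-\beta s}Q)>0$ and $J=\sqrt r\,|p'|$. The ratio $I/S$ for the body $e^{-\beta s}Q$ equals $\lambda(s)=(\beta r(s))^{-1/2}$.

Fix a small $\epsilon>0$ and let
$$\Omega=\{s\in[-A,A]:\ \epsilon^2\leq r(s)\leq\epsilon^{-2},\ \ \epsilon^2\leq p(s)\leq1-\epsilon^2\}.$$
Inequality (\ref{seven}) with $\lambda=\epsilon/\sqrt\beta$ reads $2\epsilon J\leq|p'|+7\epsilon^2$. So $J\leq7\epsilon$ wherever $r>\epsilon^{-2}$. Where $r<\epsilon^2$ we have $J\leq\epsilon|p'|$. On the rest of $[-A,A]\setminus\Omega$ we have $J\leq|p'|/\epsilon$, and the integral of $|p'|$ over that set is at most $2\epsilon^2$. Altogether,
$$\int_{[-A,A]\setminus\Omega}J\leq(14A+3)\epsilon.$$
It therefore suffices to bound $\limsup\int_\Omega\psi J$ for fixed $\epsilon$. Note that $\lambda(s)\to\infty$ uniformly on $\Omega$.

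Theorem \ref{ent} with $\lambda=\lambda(s)$ gives $r|p'|\leq p\log(1/p)+o(1)$ on $\Omega$. Hence
$$\int_\Omega J^2\leq\int_0^1p\log\frac1p\,dp+o(1)=\frac14+o(1),$$
and the first assertion follows from the Cauchy--Schwarz inequality.

Now let $\psi=\varphi$. The function $\ell(s)=\log\log(1/p(s))$ is increasing, it is uniformly bounded on $\Omega$, and $|p'|=G(\ell)\ell'$. For $s'<s$ in $\Omega$, Lemma \ref{dil}, applied to $e^{-\beta s}Q$ with the dilation factor $e^{\beta(s-s')}$, gives
$$e^{\ell(s')}\geq e^{-(s-s')/r(s)}e^{\ell(s)}-o(1).$$
Thus, uniformly in such $s'$ and $s$,
\begin{equation}\label{chord}
s-s'\geq r(s)\big(\ell(s)-\ell(s')\big)-o(1).
\end{equation}

Fix a small $\delta>0$. Use $\ell$ as the variable of integration, and write the integral as the average of its Riemann sums over the translates of $\delta\mathbb Z$. Unless the integral vanishes, we obtain points $s_0<\dots<s_m$ in $\Omega$ such that, with $\ell_k=\ell(s_k)$ and $r_k=r(s_k)$,
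\begin{equation}\label{riem}
\ell_k-\ell_{k-1}\geq\delta,\qquad\int_\Omega\varphi J\leq\sum_{k=0}^m\delta\,G(\ell_k)\varphi(s_k)\sqrt{r_k}.
\end{equation}
The numbers $m,\ell_k,s_k,r_k$ stay bounded as $\beta\to0$. Pass to a subsequence which realizes $\limsup\int_\Omega\varphi J$ and along which they all converge, and keep the same letters for the limits. By (\ref{chord}),
$$s_k-s_j\geq r_k(\ell_k-\ell_j)>0\quad\text{for }j<k.$$
Lemma \ref{concave} in the appendix provides a concave, strictly increasing function $\omega:[\ell_0,\ell_m]\to[-A,A]$, affine between consecutive nodes, such that
$$\varphi(s_k)\sqrt{r_k}\leq\varphi(\omega(\ell_k))\sqrt{\omega'(t)}\quad\text{for }t\in(\ell_{k-1},\ell_k).$$

Each term of the sum in (\ref{riem}) is at most $\delta/\epsilon$. Discard the term $k=0$, and the at most $2A/\sqrt\delta$ terms for which $\omega(\ell_k)-\omega(\ell_k-\delta)>\sqrt\delta$. Since $\log G$ and $\log\varphi$ are locally Lipschitz, each remaining term is at most
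$$(1+C\sqrt\delta)\int_{\ell_k-\delta}^{\ell_k}G(t)\varphi(\omega(t))\sqrt{\omega'(t)}\,dt,$$
where $C=C(A,\epsilon)$. By Lemma \ref{affine} in the appendix, these integrals add up to at most $\kappa$. So $\limsup\int_\Omega\varphi J\leq\kappa+C'(A,\epsilon)\sqrt\delta$, and we let $\delta\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{ub}.}
Assume that $R_n=1$, and write $w=w_n$. The hypotheses imply that $(|X_n|-1)/w$ converges in law, together with its first two moments, to the distribution with density $\psi$. So the lower bound in (\ref{ub-eq}) follows from Theorem \ref{lb}, and the two expressions in (\ref{exact}) agree when $\psi=\varphi$.

For the upper bounds, associate with a Borel function $\chi\geq0$ on $\R$ the quantities
$$f_\chi(x)=\frac{\chi(w^{-1}\log|x|)}{w\,|\mathbb S^{n-1}|\,|x|^n},\qquad\Gamma^*(\chi)=\sqrt{\frac wn}\ \sup_K\int_{\partial K}f_\chi,$$
where $K$ runs over convex bodies. By truncation, allowing unbounded closed convex sets with interior does not change the supremum. The density of $X_n$ is $f_{\psi_n}$. The coarea formula for the distance to a convex set therefore gives
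$$\sqrt{w/n}\ \Gamma(X_n)\leq\Gamma^*(\psi_n).$$
The functional $\Gamma^*$ is monotone and sublinear. By dilation, $\Gamma^*(\chi(\cdot-k))=e^{-wk}\Gamma^*(\chi)$.

Fix $A>0$ and a positive continuous function $\chi$. Choose
$$\beta=\max\big(\sqrt w,(nw)^{-1/2}\big),\qquad\delta=w/\beta,\qquad\tau=\sqrt{\delta/n}.$$
Then $\beta\to0$, $\delta\to0$, $\tau=o(w)$ and $\tau\sqrt\beta=\sqrt{w/n}$. Let $U$ be uniform on the sphere of radius $\sqrt{1-\delta}$ and independent of $Z$, and put $V_s=U+\tau e^{\beta s}Z$. The measure
$$\int_{-A-1}^{A+1}\chi(s)\,P(V_s\in\cdot\,)\,ds$$
has a continuous rotation invariant density, which we write as $f_{\bar\chi}$. Conditioning on $U$, we get
\begin{equation}\label{mix}
\sqrt{\frac wn}\int_{\partial K}f_{\bar\chi}=\E\,\sqrt\beta\int_{-A-1}^{A+1}\chi(s)\,e^{-\beta s}\,S\Big(e^{-\beta s}\,\frac{K-U}\tau\Big)ds.
\end{equation}

To compare $\bar\chi$ with $\chi$, note that
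$$|V_s|^2=1+\delta(e^{2\beta s}-1)+2\tau e^{\beta s}\ip{U}{Z}+\delta e^{2\beta s}\Big(\frac{|Z|^2}n-1\Big).$$
The last two terms, and their derivatives in $s$, are $O(\tau)=o(w)$ in probability, while $\delta\beta=w$. So, with probability $1-o(1)$, the map $s\mapsto w^{-1}\log|V_s|$ is within $o(1)$ of the identity in $C^1[-A-1,A+1]$. On this event it carries $\chi(s)ds$ to a measure whose density on $[-A,A]$ is at least $(1-o(1))\chi$. Averaging over $(U,Z)$ gives $\bar\chi\geq(1-o(1))\chi$ on $[-A,A]$. By (\ref{mix}) and Proposition \ref{avg},
\begin{equation}\label{bulk}
\limsup\Gamma^*(\chi1_{[-A,A]})\leq\tfrac12\|\chi\|_{L^2[-A-1,A+1]},\qquad\limsup\Gamma^*(\varphi1_{[-A,A]})\leq\kappa.
\end{equation}
By monotonicity, the first bound extends to all continuous $\chi\geq0$.

In particular, for large $n$ we have $\Gamma^*(1_{[-1,1]})\leq2$, and so $\Gamma^*(1_{[k-1,k+1]})\leq2e^{|k|/2}$ for all $k\in\mathbb Z$. By our hypotheses,
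$$\psi_n\leq(\psi+o(1))1_{[-A,A]}+C\sum_{|k|\geq A}e^{-|k|}1_{[k-1,k+1]}.$$
Hence $\limsup\Gamma^*(\psi_n)\leq\limsup\Gamma^*(\psi1_{[-A,A]})+C'e^{-A/2}$. Apply (\ref{bulk}) and let $A\to\infty$. $\square$

\subsection{Proof of Corollary \ref{cor}.}
We use the following fact \cite[Proposition 2]{CS}: if log-concave densities $\psi_n$ converge weakly to $\varphi$, then $\sup_se^{|s|}|\psi_n(s)-\varphi(s)|\to0$. If $X_n$ has density $f(|x|)$, then $\psi_n(s)$ is proportional to $e^{nw_ns}f(R_ne^{w_ns})$.

For $f(r)=C_{n,p}e^{-r^p/p}$, take $R_n=n^{1/p}$ and $w_n=(pn)^{-1/2}$. Then $\psi_n$ is proportional to the log-concave function $\exp\big(-\frac np(e^{pw_ns}-1-pw_ns)\big)$, which tends to $e^{-s^2/2}$. So Theorem \ref{ub} applies. The case $p=2$ is the Gaussian one.

In the last assertion, take $R_n=\E|X_n|$ and $w_n=\sqrt{\Var|X_n|}/R_n$. The standardized norm is at least $-1/w_n$, so its asymptotic normality forces $w_n\to0$. It follows that $\psi_n\to\varphi$ weakly. Since $f$ is log-concave and non-increasing, $\psi_n$ is log-concave and $e^{-nw_ns}\psi_n(s)$ is non-increasing. There is no $c$ for which $e^{-cs}\varphi(s)$ is non-increasing, and so $nw_n\to\infty$. Again Theorem \ref{ub} applies. $\square$

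\medskip

For profiles other than the normal one, (\ref{ub-eq}) in general leaves a gap.

\begin{question}
Is the lower bound in (\ref{ub-eq}) the exact asymptotics for every continuous log-concave density $\psi$?
\end{question}

\section{Appendix}

The first lemma replaces a sequence by a concave one, without loss at any node.

\begin{lemma}\label{concave}
Fix $\ell_0<\dots<\ell_m$. For $y=(y_0,\dots,y_m)$ and $1\leq k\leq m$ let
$$r_k(y)=\min_{j<k}\frac{y_k-y_j}{\ell_k-\ell_j},\qquad P_k(y)=\varphi(y_k)^2\,r_k(y).$$
For every sequence $s_0<\dots<s_m$ there is a sequence $s_0=y_0<\dots<y_m\leq s_m$ such that $P_k(y)\geq P_k(s)$ for all $k$, and the piecewise affine function through the points $(\ell_k,y_k)$ is concave.
\end{lemma}
\begin{proof}
Consider all $y$ with $y_0=s_0$, $y_m\leq s_m$ and $P_k(y)\geq P_k(s)$ for all $k$. Since $P_k(s)>0$, they are strictly increasing and form a compact set. Choose one which maximizes $\sum_kP_k(y)$, and suppose that it is not concave.

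Write $p_i=(\ell_i,y_i)$. Let $k$ be the first node at which the slope increases, and let $L$ be the affine function whose graph passes through $p_{k-1}$ and $p_k$. There is $j<k$ such that $p_j,\dots,p_k$ lie on this line and all earlier points lie strictly below it. The point $p_{k+1}$ lies strictly above it.

The function $\Psi(t)=(t-y_j)\varphi(t)^2$ is strictly log-concave on $(y_j,\infty)$. Let $t^*$ be its maximum point. For $i>j$,
\begin{equation}\label{Pi}
P_i(y)\leq\frac{\Psi(y_i)}{\ell_i-\ell_j},
\end{equation}
with equality if no point preceding $p_i$ lies above the line through $p_j$ and $p_i$.

Suppose that $y_k\geq t^*$. Replace every $y_i$ by $\min(y_i,L(\ell_i))$. If $y_i$ is unchanged, then $r_i$ does not decrease. If $y_i$ is lowered, as it is for $i=k+1$, then it stays above $t^*$ and (\ref{Pi}) becomes an equality. So in that case $P_i$ strictly increases.

Suppose that $y_k<t^*$. For $j<i\leq k$, replace $y_i$ by $y_i+\epsilon(\ell_i-\ell_j)$ with a small $\epsilon>0$. For these $i$, equality in (\ref{Pi}) persists, so $P_i$ strictly increases. The moved points stay below the chord $[p_j,p_{k+1}]$. For $i>k$, the line through $p_i$ with slope $r_i$ lies on or above this chord, so $r_i$ is unchanged.

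In both cases we have contradicted the maximality of $y$.
\end{proof}

The second lemma says that affine functions are optimal among concave ones. Its last step is a sign change argument in the spirit of van Zwet \cite{vz}.

\begin{lemma}\label{affine}
Let $\omega$ be concave, strictly increasing and piecewise affine on a compact interval $T$. Then
$$\mathcal I:=\int_TG(t)\varphi(\omega(t))\sqrt{\omega'(t)}\,dt\leq\kappa.$$
\end{lemma}
\begin{proof}
Let $U$ be a random variable whose density is the integrand divided by $\mathcal I$, and let $V=\omega(U)$. Their differential entropies satisfy $h(V)=h(U)+\E\log\omega'(U)$. Therefore
\begin{equation}\label{logI}
\log\mathcal I=\tfrac12\big(h(U)+h(V)\big)+\E\log G(U)+\E\log\varphi(V).
\end{equation}
Choose $a>0$ and $b$ so that $\tilde U=aV+b$ has the same mean and variance as $U$. By Jensen's inequality, every bounded random variable $W$ with a bounded density satisfies
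$$\log\kappa\geq\tfrac12\log a+h(W)+\E\log G(aW+b)+\E\log\varphi(W).$$
Apply this to $W=V$ and to $W=(U-b)/a$. These variables have the same second moment, and the entropy of the latter is $h(U)-\log a$. Averaging the two inequalities and subtracting (\ref{logI}), we get
$$\log\kappa-\log\mathcal I\geq\tfrac12\big(\E\log G(\tilde U)-\E\log G(U)\big)=\tfrac12\big(\E e^U-\E e^{\tilde U}\big).$$

It remains to show that $\E e^{\tilde U}\leq\E e^U$. Write $\tilde U=q(U)$, where $q=a\omega+b$ is concave and increasing. We may assume that $q$ is not the identity. With respect to the law of $U$, the function $q(t)-t$ is orthogonal to $1$ and to the strictly increasing function $q(t)+t$. So it changes sign at least twice. By concavity it has exactly two zeros $t_1<t_2$, it is positive between them, and it is negative outside $[t_1,t_2]$.

Let $\chi(x)=e^x-c_1x-c_0$ be chosen to vanish at $t_1$ and $t_2$. It is negative between these points and positive outside. Since $q$ is increasing and fixes $t_1$ and $t_2$, neither of these points lies strictly between $t$ and $q(t)$. Hence
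$$\int_t^{q(t)}\chi(x)\,dx\leq0\quad\text{for all }t\in T.$$
Put $t=U$ and take expectations. The polynomial terms cancel, because $U$ and $\tilde U$ have the same first two moments. What remains is $\E e^{\tilde U}-\E e^U\leq0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ball} K. Ball, \emph{The reverse isoperimetric problem for Gaussian measure}, Discrete Comput. Geom. 10 (1993), 411--420.

\bibitem{bent} V. Bentkus, \emph{On the dependence of the Berry--Esseen bound on dimension}, J. Statist. Plann. Inference 113 (2003), 385--402.

\bibitem{BGHT} S. Brazitikos, A. Giannopoulos, A. Hmadi, N. Tziotziou, \emph{On the maximal perimeter of isotropic log-concave probability measures}, arXiv:2602.03831.

\bibitem{CS} M. Cule, R. Samworth, \emph{Theoretical properties of the log-concave maximum likelihood estimator of a multidimensional density}, Electron. J. Stat. 4 (2010), 254--270.

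\bibitem{DNS} A. De, S. Nadimpalli, R. A. Servedio, \emph{Convex influences}, Innovations in Theoretical Computer Science (ITCS), 2022.

\bibitem{EGT} A. Eskenazis, A. Giannopoulos, N. Tziotziou, \emph{Functional perimeter and the dimensional Brunn--Minkowski inequality for log-concave measures}, arXiv:2605.02747.

\bibitem{hu} Y. Hu, \emph{It\^o--Wiener chaos expansion with exact residual and correlation, variance inequalities}, J. Theoret. Probab. 10 (1997), 835--848.

\bibitem{IX} P. Ivanisvili, X. Xie, \emph{Grokability in five inequalities}, arXiv:2605.05193.

\bibitem{KL} B. Klartag, J. Lehec, \emph{Thin-shell bounds via parallel coupling}, preprint, 2025.

\bibitem{LT} M. Ledoux, M. Talagrand, \emph{Probability in Banach Spaces}, Springer, 1991.

\bibitem{L1} G. V. Livshyts, \emph{Maximal surface area of a convex set in $\R^n$ with respect to exponential rotation invariant measures}, J. Math. Anal. Appl. 404 (2013), 231--238.

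\bibitem{L2} G. V. Livshyts, \emph{Maximal surface area of a convex set in $\R^n$ with respect to log concave rotation invariant measures}, arXiv:1308.4202.

\bibitem{L} G. V. Livshyts, \emph{Some remarks about the maximal perimeter of convex sets with respect to probability measures}, arXiv:1904.06814.

\bibitem{NP} S. Nadimpalli, C. Pascale, \emph{On the maximal Gaussian perimeter of convex sets, revisited}, arXiv:2508.20079.

\bibitem{naz} F. Nazarov, \emph{On the maximal perimeter of a convex set in $\R^n$ with respect to a Gaussian measure}, Geometric Aspects of Functional Analysis, Lecture Notes in Math. 1807, Springer, 2003, 169--187.

\bibitem{pan} D. Panchenko, \emph{A note on Talagrand's positivity principle}, arXiv:0708.2453.

\bibitem{raic} M. Rai\v c, \emph{A multivariate Berry--Esseen theorem with explicit constants}, Bernoulli 25 (2019), 2824--2853.

\bibitem{vz} W. R. van Zwet, \emph{Convex Transformations of Random Variables}, Mathematisch Centrum, Amsterdam, 1964.

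\end{thebibliography}

\end{document}
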